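\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{claim}[definition]{Claim}
\newtheorem{problem}[definition]{Problem}
\newtheorem{fact}[definition]{Fact}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ar}{\mathrm{ar}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\begin{document}
\title{\bf\Large Removing one edge lowers the Tur\'{a}n density\\ of every complete $3$-graph}
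\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\pi(K_{\ell}^{3-})<\pi(K_{\ell}^{3})$ for every $\ell\ge 4$, where $K_{\ell}^{3-}$ is the complete $3$-graph on $\ell$ vertices with one edge removed. This answers the $3$-uniform case of a question of Deng--Hou--Liu--Yang. It also gives the exact anti-Ramsey number of up to linearly many disjoint copies of $K_\ell^3$ in terms of its Tur\'{a}n number. More generally, deleting the edges of induced $3$-partite subgraphs strictly lowers the Tur\'{a}n density of every nondegenerate family of $3$-graphs. The analogue of this general statement fails in every uniformity $r\ge4$.

The main ingredient is a structural theorem that holds for all hypergraph Tur\'{a}n problems. Every family of $r$-graphs has an extremal limit object that uses randomness only on sets of at most $\lfloor r/2\rfloor$ vertices, and this bound is best possible. In particular, every $3$-uniform Tur\'{a}n density is attained by a measurable subset of the unit cube.

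\medskip
\textbf{Keywords:} Tur\'{a}n density, complete hypergraphs, hypergraph limits, anti-Ramsey problem.
\end{abstract}

\section{Introduction}\label{SEC:intro}
For $r\ge2$, an \textbf{$r$-graph} $\cH$ is a set of $r$-element subsets, called edges, of a finite set $V(\cH)$. It has $|\cH|$ edges and $v(\cH)$ vertices. We write $K_\ell^r$ for the complete $r$-graph on $\ell$ vertices, and $K_\ell^{r-}$ for the result of deleting one of its edges. An $r$-graph is \textbf{$r$-partite} if its vertices can be split into $r$ possibly empty classes so that each edge meets all of them.

Forbidden families in this paper are nonempty, may be infinite, and consist of $r$-graphs with at least one edge. For such a family $\cF$, the \textbf{Tur\'{a}n number} $\ex(n,\cF)$ is the largest size of an $n$-vertex $r$-graph that is \textbf{$\cF$-free}, meaning that none of its subgraphs is isomorphic to a member of $\cF$. The limit $\pi(\cF)$ of $\ex(n,\cF)/\binom nr$ is the \textbf{Tur\'{a}n density}. We call $\cF$ \textbf{nondegenerate} when $\pi(\cF)>0$. By a theorem of Erd\H{o}s~\cite{Erd64}, this happens exactly when no member of $\cF$ is $r$-partite.

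Let $F_-\coloneqq\{F\setminus\{e\}\colon e\in F\}$. Tur\'{a}n's theorem and the Erd\H{o}s--Stone--Simonovits theorem show that $\pi(F_-)<\pi(F)$ whenever $F$ is a complete graph on at least three vertices. Deng--Hou--Liu--Yang~\cite{DHLY24} found that, in any uniformity, this inequality yields exact anti-Ramsey results for disjoint copies of $F$, even if $\pi(F)$ is unknown. This led them to the following question.

\begin{problem}[{\cite[Problem~6.2]{DHLY24}}]\label{PROB:main}
For $r\ge3$, which $r$-graphs $F$ satisfy $\pi(F_-)<\pi(F)$? Does $\pi(K_\ell^{r-})<\pi(K_\ell^r)$ hold whenever $\ell>r$?
\end{problem}

No value of $\pi(K_\ell^r)$ with $\ell>r\ge3$ is known; see~\cite{Kee11} for background. For very small $\ell$ one can compare numerical bounds, such as $\pi(K_4^{3-})\le 1/3<5/9\le\pi(K_4^3)$. In general, the classical estimates of de Caen~\cite{dC83} and Tur\'{a}n,
\begin{align*}
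\frac{2}{(\ell-1)(\ell-2)}\le 1-\pi(K_\ell^3)\le\frac{4}{(\ell-1)^2},
\end{align*}
are much too far apart for this purpose. Moreover, Ma--Zhao~\cite{MZ26} recently proved that the upper estimate, which Tur\'{a}n conjectured to be tight, is strict for every $\ell\ge5$.

The closest earlier work is that of Liu--Sch\"{u}lke--Wang--Yang--Zhang~\cite{LSWYZ24}. They gave a criterion for separating two Tur\'{a}n densities without computing either, and deduced that $\pi(K_{\ell-1}^r)<\pi(K_\ell^r)$. Their criterion needs the smaller hypergraph to lose a vertex or several edges, so it does not apply to $K_\ell^{r-}$ and $K_\ell^r$.

We answer the second question of Problem~\ref{PROB:main} for $r=3$.

\begin{theorem}\label{THM:clique}
For every $\ell\ge4$, we have $\pi(K_\ell^{3-})<\pi(K_\ell^3)$.
\end{theorem}

Since $K_{\ell-1}^3\subseteq K_\ell^{3-}$, this strengthens the $3$-uniform case of the inequality from~\cite{LSWYZ24}. It is a special case of a separation theorem for all nondegenerate families of $3$-graphs (Theorem~\ref{THM:separation}). That theorem rests on a result about extremal limit objects in arbitrary uniformity (Theorem~\ref{THM:rank}). We do not settle the question for complete $r$-graphs with $r\ge4$, and we show that the general separation theorem is false in those uniformities.

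\textbf{Notations.} For $X\subseteq V(\cH)$, let $\cH[X]$ be the subgraph induced by $X$. The $r$-graph $\cH\setminus\cH[X]$ has vertex set $V(\cH)$ and consists of the edges of $\cH$ not contained in $X$. Let $\cS_k(V)$ be the set of nonempty subsets of $V$ of size at most $k$. We identify $\T\coloneqq\mathbb R/\mathbb Z$ with $[0,1)$, and write $\mu$ for Lebesgue measure on any finite power of $\T$.

\subsection{The separation theorem}
The operation that lowers the Tur\'{a}n density is the following.

\begin{definition}
For a nondegenerate family $\cF$ of $r$-graphs, let
\begin{align*}
\cD(\cF)\coloneqq\left\{F\setminus F[X]\colon F\in\cF,\ X\subseteq V(F),\ \text{and $F[X]$ is $r$-partite}\right\}.
\end{align*}
\end{definition}

Every member of $\cD(\cF)$ has an edge, because no member of $\cF$ is $r$-partite. Taking $X=\emptyset$ shows that $\cF\subseteq\cD(\cF)$, so $\pi(\cD(\cF))\le\pi(\cF)$. For graphs the inequality is strict: if $X$ is the union of two classes of an optimal coloring of $F$, then $F\setminus F[X]$ has smaller chromatic number than $F$. No comparable formula for Tur\'{a}n densities is available when $r=3$, but the conclusion still holds.

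\begin{theorem}\label{THM:separation}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every nondegenerate family $\cF$ of $3$-graphs satisfies $\pi(\cD(\cF))<\pi(\cF)$.
\item For every $r\ge4$, there is an infinite family $\cF$ of $r$-graphs with $\pi(\cD(\cF))=\pi(\cF)=1/2$.
\end{enumerate}
\end{theorem}

We prove part (i) in Section~\ref{SEC:separation} and part (ii) in Section~\ref{SEC:sharp}.

\subsection{Extremal limits of low rank}
We work with the limit objects of Elek--Szegedy~\cite{ES12}. An \textbf{$r$-graphon} is a Borel function $W\colon\T^{\cS_{r-1}([r])}\to[0,1]$ that is invariant under the coordinate permutations induced by permutations of $[r]$. Given $\bx=(x_S)\in\T^{\cS_{r-1}(V)}$ and an $r$-set $e\subseteq V$, let $\bx_e$ be the restriction of $\bx$ to $\cS_{r-1}(e)$. We evaluate $W(\bx_e)$ using any bijection between $e$ and $[r]$; by invariance, the choice does not matter. For an $r$-graph $F$, put
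\begin{align*}
\tau(F,W)\coloneqq\int_{\T^{\cS_{r-1}(V(F))}}\ \prod_{e\in F}W(\bx_e)\,\mathrm d\bx
\qquad\text{and}\qquad
\rho(W)\coloneqq\int W\,\mathrm d\mu.
\end{align*}

\begin{definition}
Let $W$ be an $r$-graphon and $\cF$ be a family of $r$-graphs.
\begin{itemize}
\item We call $W$ \textbf{$\cF$-free} if $\tau(F,W)=0$ for all $F\in\cF$, and \textbf{extremal} for $\cF$ if in addition $\rho(W)=\pi(\cF)$.
\item Following Coregliano--Razborov~\cite{CR23}, we say that $W$ has \textbf{rank} at most $k$ if it depends only on the coordinates $x_S$ with $|S|\le k$.
\end{itemize}
\end{definition}

In general, all coordinates are needed to describe a limit of $r$-graphs. For instance, the triangles of a random graph form a $3$-graph whose limit depends on the pair coordinates (see~\cite{Zha15}). To attain a Tur\'{a}n density, however, one never needs the upper half of the levels.

\begin{theorem}\label{THM:rank}
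\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every $r\ge2$, every family of $r$-graphs has a $\{0,1\}$-valued extremal $r$-graphon of rank at most $\lfloor r/2\rfloor$.
\item For every $r\ge4$, some family of $r$-graphs has no extremal $r$-graphon of rank at most $\lfloor r/2\rfloor-1$.
\end{enumerate}
\end{theorem}

For $r=3$, part (i) says that $\pi(\cF)$ is attained by a symmetric Borel subset of $[0,1)^3$. Exact attainment is essential for our application. We will improve an extremal construction on a set whose measure is positive but not otherwise controlled, so we cannot afford any fixed initial loss.

We prove part (i) in Section~\ref{SEC:rank} and part (ii) in Section~\ref{SEC:sharp}.

\subsection{Applications}
Theorem~\ref{THM:separation} gives a sufficient condition for the inequality in Problem~\ref{PROB:main} that can be checked on sets of at most six vertices.

\begin{corollary}\label{CORO:one-edge}
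Let $F$ be a $3$-graph with at least two edges. If $F[e\cup f]$ is not $3$-partite for any two distinct edges $e,f\in F$, then $\pi(F_-)<\pi(F)$. In particular, this holds if $v(F)\ge4$ and every four vertices of $F$ span at least three edges.
\end{corollary}

\begin{proof}
Such an $F$ is nondegenerate, and its induced $3$-partite subgraphs have at most one edge. Hence $\cD(\{F\})=\{F\}\cup F_-$. This family has the same Tur\'{a}n density as $F_-$, so Theorem~\ref{THM:separation}~(i) applies. For the last assertion, note that $|e\cup f|\ge4$ and that a $3$-partite $3$-graph on four vertices has at most two edges.
\end{proof}

Theorem~\ref{THM:clique} is the case $F=K_\ell^3$. The last assertion also covers the complement of every partial Steiner triple system on at least four points.

Let $tF$ be the union of $t$ vertex-disjoint copies of $F$. The \textbf{anti-Ramsey number} $\ar(n,tF)$, which goes back to Erd\H{o}s--Simonovits--S\'{o}s~\cite{ESS75}, is the least $N$ such that every coloring of the edges of $K_n^3$ with exactly $N$ colors has a copy of $tF$ with no repeated color. The only nondegenerate complete $3$-graph among the applications in~\cite{DHLY24} is $K_4^3$, for which the range is $t=O(\sqrt n)$. Combining their theorems with Corollary~\ref{CORO:one-edge} gives all of them, in a linear range.

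\begin{corollary}\label{CORO:anti-Ramsey}
Let $F$ be a $3$-graph with $v(F)\ge4$ in which every four vertices span at least three edges, for example $K_\ell^3$ with $\ell\ge4$. There is $\delta>0$ such that, for all large $n$ and all integers $0\le t\le\delta n$,
\begin{align*}
\ar(n,(t+2)F)=\binom n3-\binom{n-t}3+\ex(n-t,F)+2.
\end{align*}
\end{corollary}

We derive this in Section~\ref{SEC:anti-Ramsey}.

\section{Proof of Theorem~\ref{THM:separation}~(i)}\label{SEC:separation}
This section assumes Theorem~\ref{THM:rank}~(i). We begin with a standard observation that takes us from graphons back to finite hypergraphs. For a $\{0,1\}$-valued $r$-graphon $W$, choose $\bx\in\T^{\cS_{r-1}([n])}$ uniformly at random and set
\begin{align*}
\mathbb H(n,W)\coloneqq\left\{e\in\tbinom{[n]}{r}\colon W(\bx_e)=1\right\}.
\end{align*}

\begin{fact}\label{FACT:sampling}
Let $W$ be an $\cF$-free $r$-graphon, and let $\widehat W$ be the indicator function of $\{W>0\}$. Then $\widehat W$ is $\cF$-free, $\mathbb H(n,\widehat W)$ is $\cF$-free with probability one, and $\rho(W)\le\rho(\widehat W)\le\pi(\cF)$.
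\end{fact}

\begin{proof}[Proof of Fact~\ref{FACT:sampling}]
The nonnegative integrands defining $\tau(F,W)$ and $\tau(F,\widehat W)$ vanish at the same points, so $\widehat W$ is $\cF$-free. A given injection $V(F)\to[n]$ embeds $F\in\cF$ into $\mathbb H(n,\widehat W)$ with probability $\tau(F,\widehat W)=0$. Up to isomorphism, only finitely many members of $\cF$ have at most $n$ vertices. Hence $\mathbb H(n,\widehat W)$ is almost surely $\cF$-free. Its expected size $\rho(\widehat W)\binom nr$ is therefore at most $\ex(n,\cF)$. Let $n\to\infty$, and note that $W\le\widehat W$.
\end{proof}

We regard a $3$-graphon of rank at most one as a symmetric function on $[0,1)^3$. Its useful feature is that a finite independent set can be thickened into an almost independent set of positive measure.

\begin{lemma}\label{LEMMA:sparse}
Let $W$ be a $\{0,1\}$-valued $3$-graphon of rank at most one with $\tau(F,W)=0$ for some $3$-graph $F$. For every $\delta\in(0,1)$, there is a finite union of intervals $U\subseteq[0,1)$ such that
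\begin{align*}
\mu(U)>0\qquad\text{and}\qquad\int_{U^3}W\,\mathrm d\mu\le\delta\,\mu(U)^3.
\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEMMA:sparse}]
Call a point of $(0,1)^3$ \emph{void} if the average of $W$ over the axis-parallel cube of side $h$ centered at that point tends to $0$ as $h\to0$. By the Lebesgue differentiation theorem, almost every point at which $W=0$ is void.

Fix an integer $q\ge6/\delta$. By Ramsey's theorem, there is $N$ such that every $F$-free $3$-graph on $N$ vertices has an independent set of size $q$. Sample $\mathbb H(N,W)$, and let $x_1,\dots,x_N$ be its vertex coordinates. With probability one,
\begin{itemize}
\item the points $x_1,\dots,x_N$ are distinct and nonzero,
\item $\mathbb H(N,W)$ is $F$-free, and
\item $(x_a,x_b,x_c)$ is void whenever $a,b,c$ are distinct and do not form an edge.
\end{itemize}
Consequently, there are distinct $p_1,\dots,p_q\in(0,1)$ such that $(p_a,p_b,p_c)$ is void for all distinct $a,b,c\in[q]$.

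Let $I_a$ be the interval of length $h$ centered at $p_a$. For small $h>0$, these intervals are disjoint subsets of $(0,1)$, and the integral of $W$ over $I_a\times I_b\times I_c$ is at most $\delta h^3/2$ for all distinct $a,b,c$. Put $U\coloneqq I_1\cup\dots\cup I_q$. At most $3q^2$ triples in $[q]^3$ have a repeated entry, so
\begin{align*}
\int_{U^3}W\,\mathrm d\mu\le q^3\cdot\frac{\delta h^3}{2}+3q^2h^3\le\delta(qh)^3=\delta\,\mu(U)^3.
\end{align*}
This proves the lemma.
\end{proof}

We now place a complete $3$-partite $3$-graph on the sparse set. Adding edges inside an independent set is an idea of Frankl--R\"{o}dl~\cite{FR84}, and complete partite hypergraphs are inserted in~\cite{LSWYZ24}. Ma--Zhao~\cite{MZ26} insert one into an independent set of a particular $K_5^3$-free construction. The role of Theorem~\ref{THM:rank} and Lemma~\ref{LEMMA:sparse} is to supply a suitable set for an arbitrary forbidden family.

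\begin{proof}[Proof of Theorem~\ref{THM:separation}~(i)]
By Theorem~\ref{THM:rank}~(i), the family $\cD(\cF)$ has a $\{0,1\}$-valued extremal $3$-graphon $W$ of rank at most one. Take the set $U$ given by Lemma~\ref{LEMMA:sparse} with $\delta=1/9$, and split it into Borel sets $U_1,U_2,U_3$ of equal measure. Define
\begin{align*}
W'(a,b,c)\coloneqq
\begin{cases}
W(a,b,c)&\text{if $(a,b,c)\notin U^3$},\\
1&\text{if each of $U_1,U_2,U_3$ contains one of $a,b,c$},\\
0&\text{otherwise}.
\end{cases}
\end{align*}
This is a $3$-graphon, and
\begin{align}\label{equ:gain}
\rho(W')\ge\rho(W)-\frac{\mu(U)^3}{9}+6\left(\frac{\mu(U)}3\right)^3=\pi(\cD(\cF))+\frac{\mu(U)^3}{9}.
\end{align}

We claim that $W'$ is $\cF$-free. Let $F\in\cF$, and suppose that $\bx=(x_v)_{v\in V(F)}$ satisfies $W'(\bx_e)=1$ for all $e\in F$. Put $X\coloneqq\{v\colon x_v\in U\}$. The sets $\{v\colon x_v\in U_i\}$ show that $F[X]$ is $3$-partite. Every edge $e\in F\setminus F[X]$ has a vertex outside $X$, and hence $W(\bx_e)=W'(\bx_e)=1$. A union bound over the possible sets $X$ gives
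\begin{align*}
\tau(F,W')\le\sum_{X\colon F[X]\text{ is $3$-partite}}\tau(F\setminus F[X],W)=0,
\end{align*}
as claimed. Now Fact~\ref{FACT:sampling} and~\eqref{equ:gain} give $\pi(\cF)\ge\rho(W')>\pi(\cD(\cF))$.
\end{proof}

\section{Proof of Theorem~\ref{THM:rank}~(i)}\label{SEC:rank}
We use two known results. In the first, $\hom(F,\cH)$ counts the maps $V(F)\to V(\cH)$ that send every edge of $F$ onto an edge of $\cH$.

\begin{theorem}[Elek--Szegedy~\cite{ES12}; see also {\cite[Theorem~1.7]{Zha15}}]\label{THM:limit}
For every infinite sequence of $r$-graphs, there are a subsequence $(\cH_i)$ and an $r$-graphon $W$ such that $\hom(F,\cH_i)/v(\cH_i)^{v(F)}\to\tau(F,W)$ for every $r$-graph $F$.
\end{theorem}

The cited versions give a Lebesgue measurable $W$. It can be made Borel by changing it on a null set and then averaging over the permutations of $[r]$.

\begin{theorem}[Gottlieb~\cite{Got66}]\label{THM:inclusion}
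Let $0\le k\le j\le r$. The $\{0,1\}$-matrix that records which $j$-subsets of $[r]$ contain which $k$-subsets has rank $\min\left\{\binom rj,\binom rk\right\}$ over $\mathbb R$.
\end{theorem}

For $r=3$, we need only that $(s_1,s_2,s_3)\mapsto(s_1+s_2,s_1+s_3,s_2+s_3)$ is invertible over $\mathbb R$.

We will replace the coordinates of large sets by sums of coordinates of smaller sets. Linear forms are a classical way to produce variables with limited independence (see~\cite{Jof74}). Here they remain independent within one edge, which preserves the edge density. They need not be independent on the vertex set of a forbidden hypergraph, and their joint distribution may even be singular. A small random perturbation deals with this.

\begin{proof}[Proof of Theorem~\ref{THM:rank}~(i)]
Apply Theorem~\ref{THM:limit} to a sequence of $\cF$-free $r$-graphs with $n$ vertices and $\ex(n,\cF)$ edges, where $n\to\infty$. Every homomorphism from $F\in\cF$ to such an $r$-graph is noninjective, so there are $O(n^{v(F)-1})$ of them. The limit $W$ is therefore $\cF$-free. Taking a single edge in Theorem~\ref{THM:limit} gives $\rho(W)=\pi(\cF)$. By Fact~\ref{FACT:sampling}, we may assume that $W$ is $\{0,1\}$-valued.

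Put $k\coloneqq\lfloor r/2\rfloor$ and $J\coloneqq\{k+1,\dots,r-1\}$. Fix a measure-preserving Borel map
\begin{align*}
\psi=(\psi_j)_{j\in\{k\}\cup J}\colon\T\to\T^{\{k\}\cup J},
\end{align*}
for instance by distributing the binary digits of the argument cyclically among the coordinates. For a finite set $V$ and $\bu\in\T^{\cS_{r-1}(V)}$, define $\by=\Phi_V(\bu)\in\T^{\cS_{r-1}(V)}$ by
\begin{align*}
y_S\coloneqq
\begin{cases}
u_S&\text{if $|S|<k$},\\[2pt]
\sum_{K\in\binom Sk}\psi_{|S|}(u_K)&\text{if $k\le|S|\le r-1$},
\end{cases}
\end{align*}
where the sum is taken in $\T$. These maps commute with relabeling the vertices and with restriction to subsets of $V$. Hence $W'\coloneqq W\circ\Phi_{[r]}$ is a $\{0,1\}$-valued $r$-graphon of rank at most $k$, and
\begin{align}\label{equ:restriction}
W'(\bu_e)=W(\by_e)\quad\text{for every $r$-set $e\subseteq V$.}
\end{align}

\begin{claim}\label{CLAIM:uniform}
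If $\bu$ is uniformly distributed, then so is $\by_e$ for every $r$-set $e\subseteq V$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CLAIM:uniform}]
The variables $u_S$ with $|S|<k$ and the variables $\psi_j(u_K)$ with $|K|=k$ and $j\in\{k\}\cup J$ are independent and uniform. Thus the vectors $(y_S)_{S\in\binom ej}$ for different $j$ are independent, and they are uniform for $j\le k$.

Let $j\in J$. Then $(y_S)_{S\in\binom ej}$ is the image of $(\psi_j(u_K))_{K\in\binom ek}$ under the matrix in Theorem~\ref{THM:inclusion}. Since $\binom rj\le\binom rk$, this matrix defines a surjective linear map over $\mathbb R$. Its entries are integers, so it induces a continuous surjective homomorphism $\T^{\binom ek}\to\T^{\binom ej}$. The image of the uniform measure under such a homomorphism is invariant under all translations, and is therefore uniform.
\end{proof}

Claim~\ref{CLAIM:uniform} gives $\rho(W')=\rho(W)=\pi(\cF)$. It remains to prove the following.

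\begin{claim}\label{CLAIM:free}
We have $\tau(F,W')=0$ for every $F\in\cF$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{CLAIM:free}]
Let $V\coloneqq V(F)$, choose $\bu$ uniformly, and put $\by\coloneqq\Phi_V(\bu)$. For $\eta\in(0,1/2)$, choose $\bz$ uniformly from $[-\eta,\eta]^{\cS_{r-1}(V)}$, independently of $\bu$. Conditioned on $\bu$, the point $\by+\bz$ is uniform on a cube of positive measure in $\T^{\cS_{r-1}(V)}$. So it almost surely avoids any given null set. Since $\tau(F,W)=0$, we obtain
\begin{align*}
\prod_{e\in F}W(\by_e+\bz_e)=0\quad\text{almost surely.}
\end{align*}
For numbers $a_e,b_e\in[0,1]$, we have $\left|\prod a_e-\prod b_e\right|\le\sum|a_e-b_e|$. Together with~\eqref{equ:restriction}, this yields
\begin{align*}
\tau(F,W')=\E\prod_{e\in F}W(\by_e)
&\le\sum_{e\in F}\E\left|W(\by_e)-W(\by_e+\bz_e)\right|\\
&\le|F|\cdot\sup_{\|\mathbf h\|_\infty\le\eta}\left\|W-W(\,\cdot+\mathbf h)\right\|_{L^1}.
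\end{align*}
The last step uses Claim~\ref{CLAIM:uniform} and the independence of $\by$ and $\bz$. Translation is continuous in $L^1$, so the right-hand side tends to $0$ with $\eta$. The left-hand side does not depend on $\eta$, and hence is zero.
\end{proof}

Thus $W'$ is extremal for $\cF$.
\end{proof}

\section{Proofs of Theorems~\ref{THM:separation}~(ii) and~\ref{THM:rank}~(ii)}\label{SEC:sharp}
Fix $r\ge4$ and let $k\coloneqq\lfloor r/2\rfloor\ge2$. Implicit constants in this section depend only on $r$. Both examples come from an ordered variant of the parity rule in Giraud's $K_5^4$-free construction~\cite{Gir90}.

Let $(V,\prec)$ be a linearly ordered set of size $n$, and let $c\colon\binom Vk\to\{-1,1\}$. Define $M(u_1,\dots,u_k)$ to be $c(\{u_1,\dots,u_k\})$ if $u_1\prec\dots\prec u_k$, and $0$ otherwise. For an $r$-set $e=\{w_1\prec\dots\prec w_r\}$, put
\begin{align*}
\sigma(e)\coloneqq\prod_{u_1\in\{w_1,w_2\}}\cdots\prod_{u_k\in\{w_{2k-1},w_{2k}\}}M(u_1,\dots,u_k)\in\{-1,1\}.
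\end{align*}
We call $\cP\coloneqq\{e\colon\sigma(e)=-1\}$ a \textbf{parity $r$-graph}. Induced subgraphs of parity $r$-graphs are again parity $r$-graphs. Choosing $c$ at random shows that some parity $r$-graph on $n$ vertices has at least $\frac12\binom nr$ edges.

For $X_1,\dots,X_k\subseteq V$, let
\begin{align*}
Q(X_1,\dots,X_k)\coloneqq\sum_{u_1^0,u_1^1\in X_1}\cdots\sum_{u_k^0,u_k^1\in X_k}\ \prod_{\omega\in\{0,1\}^k}M(u_1^{\omega_1},\dots,u_k^{\omega_k}),
\end{align*}
and abbreviate $Q(X,\dots,X)$ to $Q(X)$. Writing $X_{\prec w}\coloneqq\{u\in X\colon u\prec w\}$, set
\begin{align*}
R(X)\coloneqq
\begin{cases}
2^{-k}Q(X)&\text{if $r=2k$},\\
2^{-k}\sum_{w\in X}Q(X_{\prec w})&\text{if $r=2k+1$}.
\end{cases}
\end{align*}

\begin{lemma}\label{LEMMA:parity}
For every $X\subseteq V$, we have $Q(X)\ge 0$ and
\begin{align*}
0\le R(X)\le R(V),\qquad|\cP[X]|=\frac12\binom{|X|}r-\frac12R(X)+O(n^{r-1}).
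\end{align*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LEMMA:parity}]
Fix $j\in[k]$. Once the variables $u_i^0,u_i^1$ with $i\ne j$ are fixed, the remaining sum over $u_j^0,u_j^1$ in $Q(X_1,\dots,X_k)$ is a square. Hence $Q$ is nonnegative, and it does not decrease when some $X_i$ with $i\neq j$ is enlarged. Since $k\ge2$ and $j$ is arbitrary, $Q$ is monotone in every argument. This gives the inequalities.

A term of $Q(X)$ is nonzero exactly when both $u_i^0,u_i^1$ precede both $u_{i+1}^0,u_{i+1}^1$ for every $i<k$. At most $kn^{2k-1}$ terms have $u_i^0=u_i^1$ for some $i$. Among the other nonzero terms, each $2k$-subset of $X$ occurs $2^k$ times, always with the value given by the product defining $\sigma$. If $r$ is odd, we apply this to $X_{\prec w}$ for each choice of the largest vertex $w$. In both cases,
\begin{align*}
R(X)=\sum_{e\in\binom Xr}\sigma(e)+O(n^{r-1})=\binom{|X|}r-2|\cP[X]|+O(n^{r-1}),
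\end{align*}
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:separation}~(ii)]
Call an $r$-graph \emph{admissible} if it is a subgraph of some $(\cP\setminus\cP[X])\cup\mathcal J$, where $\cP$ is a parity $r$-graph, $X\subseteq V(\cP)$, and $\mathcal J$ is an $r$-partite $r$-graph on $X$. By passing to induced subgraphs, we can always take the subgraph to be spanning. Let $\cF$ consist of all $r$-graphs that are not admissible. Then the $\cF$-free $r$-graphs are exactly the admissible ones.

By Lemma~\ref{LEMMA:parity}, the size of an admissible $r$-graph on $n$ vertices is at most
\begin{align*}
|\cP|-|\cP[X]|+|\mathcal J|
&\le\frac12\binom nr-\frac{R(V)-R(X)}2-\frac12\binom{|X|}r+\left(\frac{|X|}r\right)^r+O(n^{r-1})\\
&\le\frac12\binom nr+O(n^{r-1}),
\end{align*}
where we used $r!/r^r<1/2$. Parity $r$-graphs are admissible, so $\pi(\cF)=1/2$.

Suppose that a parity $r$-graph $\cP$ contains $F\setminus F[X]$, where $F[X]$ is $r$-partite. Then $F\subseteq(\cP\setminus\cP[X])\cup F[X]$, and hence $F\notin\cF$. Thus every parity $r$-graph is $\cD(\cF)$-free, and $1/2\le\pi(\cD(\cF))\le\pi(\cF)=1/2$.
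\end{proof}

For the second example we use the standard box norm inequality (see e.g.~\cite{Gow07}). If $Y\subseteq V$ and each $f_i\colon Y^k\to[-1,1]$ does not depend on the $i$-th coordinate, then $k$ applications of the Cauchy--Schwarz inequality give
\begin{align}\label{equ:box}
\Bigg|\sum_{\bu\in Y^k}M(\bu)\prod_{i=1}^kf_i(\bu)\Bigg|\le n^k\left(\frac{Q(Y)}{n^{2k}}\right)^{1/2^k}.
\end{align}

\begin{proof}[Proof of Theorem~\ref{THM:rank}~(ii)]
Let $\cG$ consist of all $r$-graphs that are contained in no parity $r$-graph. Lemma~\ref{LEMMA:parity} and the random choice of $c$ show that $\pi(\cG)=1/2$. Suppose that $\cG$ has an extremal $r$-graphon $W$ of rank at most $k-1$. By Fact~\ref{FACT:sampling}, we may assume that $W$ is $\{0,1\}$-valued. View $W$ as a function on $\T^{\cS_{k-1}([r])}$. The Lebesgue differentiation theorem gives a product of intervals $B=\prod_{S\in\cS_{k-1}([r])}I_S$ with $\mu(B)>0$ and $\int_BW\,\mathrm d\mu\ge\frac34\mu(B)$.

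Sample $\cH\coloneqq\mathbb H(n,W)$ using the coordinates $\bx$. Almost surely, $\cH$ is contained in a parity $r$-graph $\cP$ on $V\coloneqq[n]$. Choose the order $\prec$ and the signs $c$ defining $\cP$ as functions of $\cH$. Since $\E|\cP|\ge\E|\cH|=\frac12\binom nr$, Lemma~\ref{LEMMA:parity} gives
\begin{align}\label{equ:R-small}
\E R(V)=O(n^{r-1}).
\end{align}
Let $Z$ be the sum of $\sigma(\{v_1,\dots,v_r\})$ over all tuples $(v_1,\dots,v_r)$ of distinct vertices that satisfy
\begin{align}\label{equ:in-box}
x_{\{v_i\colon i\in S\}}\in I_S\quad\text{for all }S\in\cS_{k-1}([r]).
\end{align}
Every edge of $\cH$ has sign $-1$, so
\begin{align}\label{equ:Z-negative}
\E Z\le\left(\mu(B)-2\int_BW\,\mathrm d\mu\right)r!\binom nr\le-\frac{\mu(B)}2\,r!\binom nr.
\end{align}

We now bound $|Z|$ for a fixed outcome. Divide the tuples into $r!$ classes according to the relative order of their entries. Within one class, rename the entries as $w_1\prec\dots\prec w_r$. Fix $w_2,w_4,\dots,w_{2k}$, and also fix $w_r$ if $r$ is odd. The remaining variables $u_i\coloneqq w_{2i-1}$, $i\in[k]$, lie in $Y$, where $Y\coloneqq V$ for even $r$ and $Y\coloneqq V_{\prec w_r}$ for odd $r$.

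One factor of $\sigma$ is $M(u_1,\dots,u_k)$. Every other factor of $\sigma$, and every condition in~\eqref{equ:in-box}, involves at most $k-1$ of the variables $u_i$. Every order constraint $w_a\prec w_{a+1}$ involves at most one of them. The sum over $u_1,\dots,u_k$ therefore has the form in~\eqref{equ:box}. Summing over the fixed vertices and the classes, and using concavity for the sum over $w_r$ when $r$ is odd, we obtain
\begin{align*}
|Z|\le r!\,n^r\left(\frac{2^kR(V)}{n^r}\right)^{1/2^k}.
\end{align*}
By~\eqref{equ:R-small} and Jensen's inequality, $\E|Z|=O(n^{r-1/2^k})$. This contradicts~\eqref{equ:Z-negative} for large $n$.
\end{proof}

\section{Proof of Corollary~\ref{CORO:anti-Ramsey}}\label{SEC:anti-Ramsey}
For a $3$-graph $F$, write $d(n)\coloneqq3\,\ex(n,F)/n$. We state the results of Deng--Hou--Liu--Yang in the case that we need.

\begin{theorem}[{\cite[Theorems~1.3 and~1.5, Proposition~1.6]{DHLY24}}]\label{THM:DHLY}
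Let $F$ be a nondegenerate $3$-graph.
\begin{enumerate}[label=(\roman*)]
\item If $\pi(F_-)<\pi(F)$, then $\ar(n,2F)=\ex(n,F)+2$ for all large $n$.
\item Let $0<c_1\le\frac{1-\pi(F)}{12v(F)}$ and $c_2>0$. Suppose that the following hold for all large $n$:
\begin{itemize}
\item (smoothness) $|\ex(n,F)-\ex(n-1,F)-d(n-1)|\le\frac{1-\pi(F)}{8v(F)}\binom n2$;
\item (boundedness) no $F$-free $3$-graph on $n$ vertices has both at least $(1-c_2)\,\ex(n,F)$ edges and a vertex of degree at least $d(n)+c_1\binom{n-1}2$.
\end{itemize}
Then there is $\delta>0$ such that, for all large $n$ and $0\le t\le\delta n$,
\begin{align*}
\ar(n,(t+2)F)=\binom n3-\binom{n-t}3+\ar(n-t,2F).
\end{align*}
\end{enumerate}
\end{theorem}

The hypotheses of part (ii) follow from the usual cloning argument (compare~\cite{HLLYZ23,Kee11}).

\begin{proof}[Proof of Corollary~\ref{CORO:anti-Ramsey}]
Let $p\coloneqq\pi(F)\in(0,1)$. Every pair of vertices of $F$ lies in an edge, since otherwise some four vertices would span at most two edges. A \emph{clone} of a vertex $v$ is a new vertex that forms edges with exactly the same pairs as $v$. No edge contains two vertices among $v$ and its clones, so a copy of $F$ uses at most one of them. Cloning therefore preserves $F$-freeness.

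Clone a vertex of maximum degree in an extremal $3$-graph on $n-1$ vertices, and delete a vertex of minimum degree from one on $n$ vertices. This shows that
\begin{align*}
d(n-1)\le\ex(n,F)-\ex(n-1,F)\le d(n).
\end{align*}
Both bounds are $(p+o(1))\binom n2$, which gives smoothness.

Put $c_1\coloneqq\frac{1-p}{24v(F)}$, $c_2\coloneqq c_1^2/4$, and $\beta\coloneqq c_1/2$. Suppose that boundedness fails for arbitrarily large $n$. In each counterexample, add $\lfloor\beta n\rfloor$ clones of the vertex of large degree. The resulting $3$-graphs are $F$-free, so counting edges and letting $n\to\infty$ gives
\begin{align*}
(1-c_2)p+3\beta(p+c_1)\le p(1+\beta)^3.
\end{align*}
Hence $\frac32c_1^2=3\beta c_1\le c_2+4\beta^2=\frac54c_1^2$, a contradiction.

Thus Theorem~\ref{THM:DHLY}~(ii) applies, and we may take $\delta\le1/2$. By Corollary~\ref{CORO:one-edge} and Theorem~\ref{THM:DHLY}~(i), we have $\ar(n-t,2F)=\ex(n-t,F)+2$ for large $n$. The formula follows.
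\end{proof}

\section{Concluding remarks}
The inequality $\pi(K_\ell^{r-})<\pi(K_\ell^r)$ remains open in general for $r\ge4$. By Theorem~\ref{THM:separation}~(ii), it cannot be obtained by extending our separation theorem to all families of $r$-graphs.

The last step of our argument does restrict any counterexample. Let $\cH$ be $K_\ell^{r-}$-free, and replace $\cH[U]$ by a $K_{r+1}^r$-free $r$-graph on $U$. A clique in the result has at most one edge inside $U$, so the result is $K_\ell^r$-free. If $\pi(K_\ell^{r-})=\pi(K_\ell^r)$, it follows that every asymptotically extremal $K_\ell^{r-}$-free $r$-graph has at least $\ex(|U|,K_{r+1}^r)-o(n^r)$ edges inside every vertex set $U$.

Our proof uses compactness and Lebesgue differentiation, and it gives no explicit bound on the gap.

\begin{problem}
Is there a constant $C$ such that $\pi(K_\ell^3)-\pi(K_\ell^{3-})\ge\ell^{-C}$ for every $\ell\ge4$?
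\end{problem}

Finally, we now know that $\pi(K_{\ell}^3)\le\pi(K_{\ell+1}^{3-})<\pi(K_{\ell+1}^3)$ for all $\ell\ge4$. Whether the first inequality is always strict was asked in~\cite{LSWYZ24}, and our method does not decide it.

\end{document}
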